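\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}{Question}
\newcommand{\MPC}{\textsf{MPC}}
\newcommand{\LOCAL}{\textsf{LOCAL}}
\newcommand{\LCL}{\textsf{LCL}}
\newcommand{\cA}{\mathcal A}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cP}{\mathcal P}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\acc}{acc}
\DeclareMathOperator{\col}{col}
\DeclareMathOperator{\out}{out}

\title{\textbf{Lower Bounds for Low-Space Massively Parallel Computation without Component Stability}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Ghaffari, Kuhn and Uitto (FOCS 2019) and Czumaj, Davies and Parter (PODC 2021) lift a $T$-round lower bound in the \LOCAL{} model to an $\Omega(\log T)$-round lower bound in low-space \emph{Massively Parallel Computation (\MPC)}, conditioned on the connectivity conjecture. Their theorems cover only \emph{component-stable} algorithms and only sublogarithmic $T$. We address both restrictions. Under the connectivity conjecture, we obtain the following.
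\begin{itemize}
\item We prove a lifting theorem for \emph{all} low-space algorithms, stable or not. It applies to non-signaling lower bounds whose hard instances have polynomial total size.
\item We deduce that every algorithm needs $\Omega(\log\log n)$ rounds for maximal independent set, maximal matching and $O(1)$-coloring on forests, which is tight. The same lower bound holds for polylogarithmic approximations of matching and vertex cover.
\item For component-stable algorithms, we extend the lifting of \LOCAL{} bounds to all $T$.
\item We show that stability cannot simply be deleted from the original theorem, even for randomized algorithms and locally checkable labelings. We give an \LCL{} problem with \LOCAL{} and non-signaling complexity $n^{\Omega(1)}$. Stable algorithms need $\Omega(\log n)$ rounds for it, whereas its \MPC{} complexity is $\Theta(\log\log n)$.
\end{itemize}
\end{abstract}

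\section{Introduction}

This paper is about the round complexity of local graph problems in low-space \MPC{} when no restriction is placed on the algorithm. Our main finding is that a fast algorithm, run on a randomly named graph with many repeated components, has an output distribution that carries almost no information over long distances. This holds however the algorithm coordinates its decisions across components, and it is enough to prove tight bounds.

\paragraph{Background.}
In low-space \MPC{} \cite{KSV10}, an $n$-node graph is spread over polynomially many machines, each with $O(n^\phi)$ words of memory for a constant $\phi<1$. Superconstant unconditional lower bounds for problems in $\mathsf P$ would separate $\mathsf{NC}^1$ from $\mathsf P$ \cite{RVW18}. Hardness is therefore based on the \emph{connectivity conjecture}, which says that telling one $n$-cycle from two $n/2$-cycles takes $\Omega(\log n)$ rounds. Many global problems are hard by direct reductions from this problem \cite{NS22}.

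For local problems such as maximal independent set (MIS), the known method is that of Ghaffari, Kuhn and Uitto \cite{GKU19}, as revised by Czumaj, Davies and Parter \cite{CDP21}. The main theorem of \cite{CDP21} turns a $T$-round \LOCAL{} lower bound, with $T\le\log^{1-\Omega(1)}n$, into an $\Omega(\log T)$ lower bound for component-stable algorithms. These are, roughly, the algorithms whose output on a component does not depend on the other components. With the lower bound of Kuhn, Moscibroda and Wattenhofer \cite{KMW16}, this gives $\Omega(\log\log n)$ for MIS, matching and vertex cover. On forests, MIS, maximal matching and $3$-coloring can be solved in $O(\log\log n)$ rounds \cite{GGJ20,GLM23}. To our knowledge, these algorithms were known to be optimal only against component-stable competitors.

Stability is a real restriction. Czumaj et al.\ give unstable deterministic algorithms that beat the lifted bounds. They also give an approximation problem that takes $O(1)$ rounds in general but $\Omega(\log\log^*n)$ rounds for randomized stable algorithms.

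\subsection{Our aims}

Our first question is the main open problem of \cite{CDP21}.

\begin{question}\label{q:all}
Does the connectivity conjecture imply lower bounds for local graph problems, and for \LCL{} problems in particular, that hold for component-unstable algorithms?
\end{question}

Balliu et al.\ \cite{BBF22} point out a second limitation: the existing lifting never gives more than $\Omega(\log\log n)$, even for problems of polynomial \LOCAL{} complexity.

\begin{question}\label{q:range}
Does the lifting theorem hold for the whole range of $T$?
\end{question}

The randomized separation of \cite{CDP21} uses a problem that is not locally checkable. This leaves room for a very strong answer to Question~\ref{q:all}.

\begin{question}\label{q:full}
For \LCL{} problems, does every $T$-round \LOCAL{} lower bound with shared randomness give an $\Omega(\log T)$ lower bound for all \MPC{} algorithms?
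\end{question}

We answer the first two questions positively and the third negatively.

\subsection{Our contributions}

\paragraph{Lifting without stability.}
An assignment of output distributions to graphs is \emph{non-signaling beyond distance $T$} if the distribution on each set of nodes is determined by the radius-$T$ neighborhood of that set \cite{GKM09,AF14}. Our main result, Theorem~\ref{thm:main}, converts any $o(\log T)$-round \MPC{} algorithm into such an assignment, up to inverse-polynomial error, on any collection of graphs of total size $n^{\delta}$. The graphs only have to look \emph{locally} like valid inputs. For example, an algorithm for forests yields solutions on graphs of high girth. This has the following consequences.

\begin{theorem}\label{thm:apps}
Assume the connectivity conjecture. Every randomized low-space \MPC{} algorithm, component-stable or not, needs the following number of rounds on $n$-node graphs.
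\begin{enumerate}
\item[(a)] $\Omega(\log\log\Delta)$ for MIS and for maximal matching on forests of maximum degree at most $\Delta$, for every $\Delta\le n$.
\item[(b)] $\Omega(\log\log_\alpha\Delta)$ for an $\alpha$-approximation of maximum matching or minimum vertex cover on graphs of maximum degree at most $\Delta$, for $2\le\alpha\le\Delta\le n$.
\item[(c)] $\Omega(\log\log_\kappa n)$ for $\kappa$-coloring forests, $\kappa\ge2$, already with maximum degree $O(\kappa\log\kappa)$.
\item[(d)] $\Omega(\log n)$ for $\kappa$-coloring bipartite graphs, for every constant $\kappa\ge2$.
\end{enumerate}
\end{theorem}

With the algorithms of \cite{GGJ20,GLM23}, the conditional complexity of MIS, maximal matching and $3$-coloring on forests is therefore $\Theta(\log\log n)$. For constant $\kappa$, part (c) concerns an \LCL{} problem.

\paragraph{Stable lifting over the whole range.}
Theorem~\ref{thm:stable} is the lifting theorem of \cite{CDP21} with no growth condition on $T$. In particular, polynomial \LOCAL{} bounds now give $\Omega(\log n)$ bounds for stable algorithms.

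\paragraph{Instability helps randomized algorithms for an \LCL{} problem.}
The next theorem answers Question~\ref{q:full}. It also shows that Theorem~\ref{thm:main} needs a bound on the total size of the hard instances.

\begin{theorem}\label{thm:lcl}
There is an \LCL{} problem $\Pi$ on graphs of maximum degree $5$ such that:
\begin{enumerate}
\item[(a)] $\Pi$ needs locality $\Omega(n^{1/4})$ in the non-signaling model, and hence in \LOCAL{} with shared randomness;
\item[(b)] for every $\phi>0$, a deterministic \MPC{} algorithm solves $\Pi$ in $O(\log\log n)$ rounds with $\widetilde O(n)$ global space;
\item[(c)] under the connectivity conjecture, every randomized algorithm for $\Pi$ needs $\Omega(\log\log n)$ rounds, and every randomized component-stable algorithm needs $\Omega(\log n)$ rounds.
\end{enumerate}
\end{theorem}

For problems that are not locally checkable, Proposition~\ref{prop:maj} gives a gap of $O(1)$ versus $\Omega(\log n)$, where \cite{CDP21} had $O(1)$ versus $\Omega(\log\log^*n)$.

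\section{A Framework for Arbitrary \MPC{} Algorithms}

\subsection{Discussion of the role of stability}

The reductions of \cite{GKU19,CDP21} spread the distance layers around a node along the paths of an $s$-$t$ connectivity instance. We keep this idea. They then run the algorithm on two different graphs with one seed and compare the outputs at one node. An unstable algorithm can defeat this comparison, for instance by hashing its whole input into the seed.

We compare distributions instead. We arrange that the algorithm receives \emph{the same graph, up to isomorphism}, whether or not $s$ and $t$ are connected. The answer affects only the position of some marked nodes, and the marks are hidden from the algorithm. After random renaming, the input has the same distribution in both cases. Any difference between the outputs at the two positions then reveals the answer.

\subsection{Graphs and problems}

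Graphs are finite and simple. Nodes and half-edges may carry input labels of $O(1)$ words, which isomorphisms and subgraphs must respect. We write $G+H$ for a disjoint union and $kG$ for $k$ disjoint copies. As in \cite{CDP21}, an \MPC{} input gives each node a globally unique \emph{name}, on which the validity of a solution may not depend. \emph{IDs}, if present, are input labels that are unique within each component. For problems that do not mention IDs, such as those of Theorem~\ref{thm:apps}, we use graphs without IDs and let the algorithm use the names as IDs. Outputs are labels of $O(1)$ words on nodes and edges.

For a tuple $S$ of distinct nodes, $B_T(G,S)$ is the subgraph induced by the nodes within distance $T$ of $S$. Pairs $(G,S)$ and $(G',S')$ \emph{have the same $T$-view} if an isomorphism $B_T(G,S)\to B_T(G',S')$ maps $S$ to $S'$ entry by entry. A graph $G$ is \emph{$T$-locally in} a family $\cG$ if $B_T(G,v)\in\cG$ for all $v$.

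The next three notions are from \cite{CDP21}. A family is \emph{normal} if it is closed under node deletion and disjoint union. A problem is \emph{$r$-radius checkable} if an output is valid exactly when each labeled, centered ball $B_r(G,v)$ lies in a prescribed collection. A problem is \emph{$R$-replicable} if the following holds for every graph $G$ with at least two nodes and every labeling $L$ of $G$. Take at least $|V(G)|^R$ copies of $G$, each labeled by $L$, and fewer than $|V(G)|$ identical, identically labeled isolated nodes. If this labeling is valid, then $L$ is valid on $G$.

Checkable problems are $0$-replicable. An \LCL{} problem is an $O(1)$-radius checkable problem with bounded degree, finite alphabets and no reference to IDs.

\begin{definition}[Non-signaling outcomes]
An \textbf{outcome} on a set $\cF$ of graphs gives each $G\in\cF$ a distribution $\mu_G$ on its output labelings. Its \textbf{success probability} is the minimum, over $G$, of the probability of a valid labeling. It is \textbf{$(T,\eps)$-non-signaling} if, whenever $(G,S)$ and $(G',S')$ have the same $T$-view, the restrictions of $\mu_G$ to $G[S]$ and of $\mu_{G'}$ to $G'[S']$ are within total variation distance $\eps$.
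\end{definition}

\subsection{Algorithms and the conjecture}

A $T$-round \LOCAL{} algorithm maps the $T$-view of a node, with IDs, and a shared random seed to an output. It defines a $(T,0)$-non-signaling outcome.

A \emph{$(\phi,c)$-algorithm}, for constants $0<\phi<1\le c$, is an \MPC{} algorithm with at most $n^c$ machines of $O(n^\phi)$ words each and a shared random seed of at most $n^c$ bits. A \emph{low-space} algorithm is a $(\phi,c)$-algorithm for some $\phi$ and $c$. Algorithms may be non-uniform, and local computation is unbounded, as in \cite{RVW18}. An algorithm takes at least one round. It \emph{solves} a problem if it succeeds with probability at least $1-1/n$ on every input. It is \emph{component-stable} \cite{CDP21} if its output at $v$ is a function of $v$, the component of $v$ without names, $n$, the maximum degree and the seed.

Sorting, aggregation and making polynomially many copies of the data take $O(1)$ rounds \cite{GSZ11}. We will sometimes run an algorithm on graphs for which it was not designed. In that case we count the messages addressed to each machine before each exchange, and stop with a default output if a space or round bound would be exceeded. This costs a constant factor in rounds.

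\paragraph{Connectivity conjecture.}
\emph{For all $\phi$ and $c$ there is $a>0$ such that, for all large even $n$, every $(\phi,c)$-algorithm that distinguishes an $n$-cycle from two $n/2$-cycles with probability at least $1-1/n$ takes at least $a\log n$ rounds.}

\medskip
The conjecture is thus assumed for non-uniform algorithms; see the end of Section~\ref{sec:apps} for the uniform case. Throughout, $n$ is sufficiently large in terms of the constants involved, and
\[
\delta=\tfrac15\min\{\phi,1-\phi\}.
\]

\subsection{The lifting theorems}

\begin{theorem}[Lifting to arbitrary \MPC{} algorithms]\label{thm:main}
Assume the connectivity conjecture. For all constants $\phi,c,r$ there is $\gamma>0$ with the following property. Let $\cP$ be an $r$-radius checkable problem and $\cG$ a normal family. Suppose that a $(\phi,c)$-algorithm solves $\cP$ on the $n$-node graphs of $\cG$ in at most $\gamma\log T$ rounds. Let $\cF$ be any set of graphs that are $T$-locally in $\cG$ and have at most $n^\delta$ nodes in total. Then there is a $(T,n^{-c})$-non-signaling outcome on $\cF$ with success probability at least $1-2/n$.
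\end{theorem}

The size bound can be traded for a loss in $n$. In the next two statements outputs are on nodes, and graphs with at most $N$ nodes have IDs from a fixed range $[N^{O(1)}]$.

\begin{corollary}\label{cor:blackbox}
Assume the connectivity conjecture. Let $\cP$ be an $O(1)$-radius checkable problem with finite input and output alphabets, apart from IDs, and let $\cG$ be normal. Suppose that no $(T,0)$-non-signaling outcome on the graphs of $\cG$ with at most $N$ nodes has success probability at least $1-1/N$. Then, for $n\ge2^{N^3}$, every low-space algorithm for $\cP$ on $\cG$ needs $\Omega(\log T)$ rounds.
\end{corollary}

By Theorem~\ref{thm:lcl}, the threshold $2^{N^3}$ cannot be lowered to $2^{N^{o(1)}}$. For stable algorithms a polynomial threshold suffices.

\begin{theorem}[Lifting to component-stable algorithms, for all $T$]\label{thm:stable}
Assume the connectivity conjecture. Let $\cP$ be $R$-replicable, $\cG$ normal and $\Delta\ge1$. Suppose that no $T$-round \LOCAL{} algorithm with shared randomness solves $\cP$ with probability at least $1-1/N$ on all graphs of $\cG$ with at most $N$ nodes and maximum degree $\Delta$. Then, for $n\ge N^{\max\{R+1,\,2/\delta\}}$, every component-stable $(\phi,c)$-algorithm for $\cP$ needs $\Omega(\log T)$ rounds on the $n$-node graphs of $\cG$ with maximum degree $\Delta$.

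If the \LOCAL{} bound holds only for deterministic algorithms, then the conclusion holds for deterministic algorithms.
\end{theorem}

This gives $\Omega(\log T(n,\Delta))$ whenever a polynomial change in $n$ changes $T(n,\Delta)$ at most polynomially. The constrained functions of \cite{CDP21} have this property, and so do $\log n$ and $n^{\Omega(1)}$.

\section{Conditional \MPC{} Lower Bounds from Non-Signaling}

We first derive from the conjecture that following $t$ pointers takes $\Omega(\log t)$ rounds. We then show that fast algorithms cannot detect a certain cut-and-paste operation on graphs. All three lifting statements follow from this fact.

\subsection{Hardness of following pointers}

In the problem $\mathrm{Chase}(k,t)$, the input consists of permutations $\pi_1,\dots,\pi_t$ of $[k]$. The task is to decide whether $\pi_t\circ\dots\circ\pi_1$ fixes $1$. The next lemma is a variant of the known $\Omega(\log D)$ bounds for connectivity at diameter $D$ \cite{BDE19,GKU19,CC22}. The layered form of the problem matters. The reductions of \cite{GKU19,CDP21} guess the layer of each path node, and succeed with probability $T^{-T}$; this is what limits them to small $T$.

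\begin{lemma}\label{lem:chase}
Assume the connectivity conjecture, and fix $\phi'<1$ and $c'$. For large $k$ and $2\le t\le k$, an algorithm that solves $\mathrm{Chase}(k,t)$ with error at most $1/3$, using $k^{c'}$ machines of space $O(k^{\phi'})$, needs $\Omega(\log t)$ rounds.
\end{lemma}

\begin{proof}
Suppose that $\rho$ rounds suffice. Replacing $\pi_1$ by $\pi_1\circ(1\;x)$ and $\pi_t$ by $(1\;y)\circ\pi_t$ lets us test whether the product maps $x$ to $y$. Do this for all $x,y$ in parallel, with $O(\log k)$ repetitions each. This multiplies up to $t$ permutations in $O(\rho)$ rounds with error at most $k^{-2}$.

Let $m$ be the largest even integer not exceeding $k/2$, and take an $m$-node instance of the cycle problem. Number its $2m$ directed edges by sorting. Let $\sigma$ map $(u,v)$ to $(v,w)$, where $w$ is the neighbor of $v$ other than $u$, and extend $\sigma$ to $[k]$ by fixed points. Then $\sigma^{m/2}$ is the identity if and only if there are two cycles. Horner's rule in base $t$ computes $\sigma^{m/2}$ with $O(\log m/\log t)$ products of at most $t$ factors. The total error is below $1/m$, so the conjecture gives $\rho\log m/\log t=\Omega(\log m)$.
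\end{proof}

\subsection{Fast algorithms cannot detect a switch}

From now on, let
\[
k=\lceil n^{(1+\phi)/2}\rceil .
\]
A \emph{$T$-collar} is a graph $C$ whose nodes are partitioned into layers $L_1,\dots,L_T$, possibly empty, so that each edge lies within a layer or joins consecutive layers. An \emph{inner cap} is a graph $I$, possibly empty, together with a set of edges joining it to $L_1$. An \emph{outer cap} $O$ is joined to $L_T$ in the same way. We write $ICO$ for the resulting graph.

A \emph{random presentation} of an $n$-node graph $H$ names its nodes by a uniformly random bijection onto $[n]$, and places nodes and edges on the machines in order of their names. Its distribution depends only on the isomorphism type of $H$. A \emph{test} is an algorithm with one output bit. We let $\acc(H)$ be the probability that the test accepts a random presentation of $H$.

\begin{lemma}[Switching]\label{lem:switch}
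Assume the connectivity conjecture. For all $\phi,c$ there is $\gamma>0$ with the following property. Let $C$ be a $T$-collar with inner caps $I,I'$ and outer caps $O,O'$, and let $X$ be any graph such that
\begin{align*}
H_1&=X+ICO+(k-1)\,I'CO',\\
H_0&=X+ICO'+I'CO+(k-2)\,I'CO'
\end{align*}
have $n$ nodes. Then every $(\phi,c)$-test with at most $\gamma\log T$ rounds has $|\acc(H_1)-\acc(H_0)|\le n^{-c}$.
\end{lemma}

\begin{proof}
If a layer is empty, then $H_0\cong H_1$. Otherwise $kT\le n\le k^2$, so $T\le k$. Since the test takes at least one round, a small $\gamma$ ensures $T\ge3$. Suppose that a $\rho$-round test has advantage greater than $n^{-c}$. We use it to solve $\mathrm{Chase}(k,T-1)$.

Given $\pi_1,\dots,\pi_{T-1}$ with product $\pi$, start with the node set $V(C)\times[k]$.
\begin{itemize}
\item For each edge $uw$ within a layer and each $j$, join $(u,j)$ to $(w,j)$.
\item For each edge $uw$ with $u\in L_i$, $w\in L_{i+1}$ and each $j$, join $(u,j)$ to $(w,\pi_i(j))$.
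\item Attach $I$ to $L_1\times\{1\}$ and $O$ to $L_T\times\{1\}$. For each $j\ne1$, attach a copy of $I'$ to $L_1\times\{j\}$ and a copy of $O'$ to $L_T\times\{j\}$.
\end{itemize}
Input labels are inherited. Finally add $X$. The collar, the caps and $X$ are hard-wired, and each edge requires at most one lookup in the input. The construction therefore takes $O(1)$ rounds.

The graph on $V(C)\times[k]$ consists of $k$ disjoint copies of $C$. The copy that starts at $L_1\times\{j\}$ ends at $L_T\times\{\pi(j)\}$. Hence the whole graph is isomorphic to $H_1$ if $\pi(1)=1$, and to $H_0$ otherwise.

Give the nodes random keys of $O(\log n)$ bits, name them by rank, sort, and run the test. The keys are distinct except with probability $n^{-c}/4$, and given this event the presentation is exactly random. So the acceptance probabilities in the two cases differ by at least $n^{-c}/2$. Running $O(n^{2c})$ independent repetitions in parallel, and comparing the number of acceptances with a hard-wired threshold, solves $\mathrm{Chase}(k,T-1)$ with error at most $1/3$.

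This takes $O(\rho)$ rounds on $k^{O(1)}$ machines of space $O(k^{\phi'})$, where $\phi'=2\phi/(1+\phi)<1$. Lemma~\ref{lem:chase} gives $\rho=\Omega(\log T)$, a contradiction for small $\gamma$.
\end{proof}

\subsection{From switching to non-signaling (proving Theorem~\ref{thm:main})}

Let $W$ be an $n$-node graph of the form $Y+\sum_{G\in\cF}kG$. Run an algorithm $\cA$ on a random presentation of $W$, and let $\mu_G$ be the distribution of its output on one copy of $G$. Any two embeddings of $G$ as a union of components of $W$ differ by an automorphism of $W$. Thus $\mu_G$ does not depend on the choice of copy. We call $(\mu_G)_{G\in\cF}$ the outcome \emph{induced by $\cA$ on $W$}.

\begin{lemma}\label{lem:ns}
Assume the connectivity conjecture. For all $\phi,c$ there is $\gamma>0$ with the following property. If each graph in $\cF$ has at most $n^\delta$ nodes, then every $(\phi,c)$-algorithm $\cA$ with at most $\gamma\log T$ rounds induces a $(T,n^{-c})$-non-signaling outcome on $W$.
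\end{lemma}

\begin{proof}
Let $(G,S)$ and $(G',S')$ have the same $T$-view, and identify the two balls. Let $L_i$ be the set of nodes at distance exactly $i$ from $S$. Then $C=B_T(G,S)-S$ is a $T$-collar. Let $I'=G[S]$, and let $I$ be $I'$ with the nodes of $S$ marked by the extra input labels $1,\dots,|S|$. Let $O$ and $O'$ be the parts of $G$ and $G'$ outside the ball. All caps keep their original edges to $C$.

Now $I'CO=G$ and $I'CO'=G'$, while $ICO$ and $ICO'$ are the marked versions of $G$ and $G'$. Write $W=X+G+(k-1)G'$, which is possible also when $G=G'$. Then $H_1$ is $W$ with $S$ marked in one copy of $G$, and $H_0$ is $W$ with $S'$ marked in one copy of $G'$.

For a set $E$ of labelings of $G[S]$, consider the following test. It runs $\cA$ with the marks hidden. It then sends the output on the marked subgraph, which has $O(n^{2\delta})$ words, to one machine, and accepts if this output lies in $E$. Its acceptance probabilities on $H_1$ and $H_0$ are the probabilities of $E$ under $\mu_G$ and $\mu_{G'}$. By Lemma~\ref{lem:switch}, applied with a larger constant $c$, they differ by at most $n^{-c}$.
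\end{proof}

It remains to prove that the induced outcome is valid, even though $W$ need not lie in $\cG$. We do this by taking the graphs of $\cF$ apart, one node at a time.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
For $G\in\cF$ with nodes $v_1,\dots,v_s$, define
\[
G_i=G-\{v_1,\dots,v_i\},\qquad D_{G,i}=B_T(G_{i-1},v_i),\qquad D^-_{G,i}=D_{G,i}-v_i .
\]
Both $D_{G,i}$ and $D^-_{G,i}$ are induced subgraphs of $B_T(G,v_i)$, so they lie in $\cG$. Let
\[
W=\sum_{G\in\cF}\Bigl(kG+2k\sum_i D^-_{G,i}\Bigr)+(\text{isolated nodes}).
\]
The sum has at most $3kn^{2\delta}\le n$ nodes. We pad it to exactly $n$ nodes with copies of a one-node graph from $\cG$. By Lemma~\ref{lem:ns}, the given algorithm $\cA$ induces a $(T,n^{-c})$-non-signaling outcome on $W$.

View $D^-_{G,i}$ as a collar, layered by distance from $v_i$ in $G_{i-1}$. Take $I=\{v_i\}$, let $O$ be the part of $G_{i-1}$ outside $D_{G,i}$, and let $I'$ and $O'$ be empty. The two graphs of Lemma~\ref{lem:switch} become
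\begin{equation}\label{eq:peel}
X+G_{i-1}+(k-1)D^-_{G,i}
\qquad\text{and}\qquad
X+D_{G,i}+G_i+(k-2)D^-_{G,i}.
\end{equation}
Starting from $W$, pass from left to right in \eqref{eq:peel} for $i=1,\dots,s$, and do so for each of the $k$ copies of each $G\in\cF$. A step uses up one copy of $D^-_{G,i}$. There are $k$ steps for each pair $(G,i)$, so enough copies always remain. After at most $kn^\delta\le n$ steps we reach an $n$-node graph $Z$ that consists only of graphs $D_{G,i}$, graphs $D^-_{G,i}$ and the padding. Hence $Z\in\cG$.

Consider the test that runs $\cA$ and accepts if the output is valid at every node. In all the graphs above, components have at most $n^\delta$ nodes. So each radius-$r$ ball can be collected on one machine in $O(r)$ rounds, and the test is slower than $\cA$ by at most a constant factor. We have $\acc(Z)\ge1-1/n$. For small $\gamma$, Lemma~\ref{lem:switch} shows that each step changes $\acc$ by at most $n^{-2}$. Therefore $\acc(W)\ge1-2/n$. A valid output on $W$ is valid on each copy of each $G\in\cF$.
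\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:blackbox}]
Suppose that an algorithm takes at most $\gamma\log T$ rounds. We may assume that $N$ is large. The set $\cF$ of graphs of $\cG$ with at most $N$ nodes has total size $2^{O(N^2)}\le n^\delta$. Theorem~\ref{thm:main} gives a $(T,1/n)$-non-signaling outcome $(\mu_G)$, which we now make exact.

Identify the output alphabet with $\mathbb Z_q$. For $\chi\in\mathbb Z_q^{V(G)}$, let $\widehat\mu_G(\chi)=\mathbf E_{x\sim\mu_G}\,e^{2\pi i\langle\chi,x\rangle/q}$. Call $(G,\chi)$ and $(G',\chi')$ equivalent if an isomorphism between the radius-$T$ balls around their supports carries $\chi$ to $\chi'$. The coefficients of equivalent pairs differ by at most $2/n$. Replace each coefficient by the average over its class, and invert the Fourier transform. This gives real functions $\nu_G$ that sum to $1$ and satisfy $|\nu_G(x)-\mu_G(x)|\le2/n$ for all $x$.

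A marginal on $S$ is determined by the coefficients supported in $S$, and the $T$-view of $S$ determines the $T$-views of its subsets. So tuples with the same $T$-view have equal marginals under $(\nu_G)$. Mixing $\nu_G$ with the uniform distribution, with weight $2q^N/n$ on the latter, keeps this property and makes all values nonnegative. The failure probability is at most $(2+4q^N)/n\le1/N$, contrary to the hypothesis.
\end{proof}

\subsection{Component-stable algorithms (proving Theorem~\ref{thm:stable})}

\begin{proof}[Proof of Theorem~\ref{thm:stable}]
Let $\cA$ be stable and take at most $\gamma\log T$ rounds. Call a graph \emph{small} if it lies in $\cG$, has at most $N$ nodes and has maximum degree $\Delta$. For small $G$, let $\out(G,v)$ be the output of $\cA$ at $v$ in an $n$-node input of maximum degree $\Delta$ that contains $G$ as a union of components. By stability, for fixed $G$ and $v$ this is a function of the seed alone.

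Let $G,G'$ be small, and let $(G,v)$ and $(G',v')$ have the same $T$-view. Then the two copies of $v$ in $G+G$ have the same $T$-view as the pair $(v,v')$ in $G+G'$. Apply Lemma~\ref{lem:ns} to $\cF=\{G+G,\,G+G'\}$, padding $W$ with isolated nodes. The two copies of $v$ always receive equal outputs. Hence
\[
\Pr[\out(G,v)\ne\out(G',v')]\le1/n .
\]

We finish as in \cite{GKU19,CDP21}. For each $T$-view that occurs in a small graph, fix a small representative $(G',v')$, and let a node with this view output $\out(G',v')$. On a small graph $G$, this \LOCAL{} algorithm agrees everywhere with $\out(G,\cdot)$, except with probability $N/n$.

Now consider $\lfloor n/|V(G)|\rfloor\ge|V(G)|^R$ copies of $G$, padded to $n$ nodes with identical isolated nodes. The algorithm $\cA$ fails on this graph with probability at most $1/n$. By replicability, $\out(G,\cdot)$ is then invalid with probability at most $1/n$. So the \LOCAL{} algorithm fails with probability at most $(N+1)/n\le1/N$, a contradiction.

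If $\cA$ is deterministic, each of these probabilities is $0$ or $1$, and hence $0$. The \LOCAL{} algorithm is then deterministic and always correct.
\end{proof}

\section{Applications: Lower Bounds for Unstable Algorithms}\label{sec:apps}

In this section we prove Theorem~\ref{thm:apps}. The hard graphs come from the distributed literature. For coloring, we use Linial's argument \cite{Lin92}, which was carried over to the non-signaling model in \cite{CR24}. For the other problems, we use the cluster trees of \cite{KMW16} (see also \cite{CL21}), with the cliques that Balliu, Ghaffari, Kuhn and Olivetti \cite{BGKO22} added to handle MIS on trees. That the bound of \cite{KMW16} extends to non-signaling outcomes was shown in \cite{Bal25}. We need a single small instance and tolerance of error, so we give the constructions in full.

\subsection{Lifts and coloring}

A \emph{$q$-lift} of a graph $H$ replaces each node by a fiber of $q$ nodes, and each edge by a perfect matching between the two fibers. The following estimates are standard; compare \cite{ALM02,BGKO22}.

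\begin{lemma}\label{lem:lift}
Let $H$ have $M\ge2$ nodes, let $g\ge3$ and $q=M^{4g}$, and fix a collection of disjoint cliques of $H$. There is a $q$-lift of $H$ in which
\begin{enumerate}
\item[(i)] at most $q/M$ nodes are within distance $g$ of a cycle of length at most $g$, and
\item[(ii)] for each fixed clique $K$, every independent set has fewer than $(2\ln|K|+5)q$ nodes above $K$.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose the matchings independently and uniformly. Fix a node $x$ of the lift, and one of the at most $2M^g$ walks of length at most $g$ that start at its image in $H$. Reveal the lift of this walk from $x$, edge by edge. If it is a cycle, its last edge is newly revealed and ends at $x$. This has probability at most $1/(q-g)\le2/q$. So the expected number of nodes on short cycles is at most $4M^{g+1}$. With probability at least $1/2$ there are at most $8M^{g+1}$ such nodes. In that case at most $16M^{2g+1}\le q/M$ nodes are within distance $g$ of them.

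For (ii), consider a set of $z=\lceil(2\ln|K|+5)q\rceil$ nodes above $K$, with $z_u\le q$ nodes in the fiber of $u$. It is independent with probability at most
\[
\prod_{\{u,w\}\subseteq K}e^{-z_uz_w/q}\le e^{-z(z-q)/(2q)}\le e^{-z(\ln|K|+2)} .
\]
There are at most $(e|K|)^z$ such sets. Hence (ii) fails with probability at most $Me^{-q}<1/2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:apps}(c) and (d)]
By Theorem~\ref{thm:main}, an $\Omega(\log T)$ bound follows if some graph with at most $n^\delta$ nodes is $T$-locally in the input family and has no proper $\kappa$-coloring.

For (c), choose $M=O(\kappa\log\kappa)$ with $M\ge2\kappa(2\ln M+5)$. Apply Lemma~\ref{lem:lift} to $K_M$ with $g=2T+2$, and delete all nodes on cycles of length at most $g$. The result is $T$-locally a forest of degree less than $M$. It has at least $Mq/2$ nodes, and its independent sets have fewer than $Mq/(2\kappa)$ nodes. So it is not $\kappa$-colorable. Its size is $M^{O(T)}$, which allows $T=\Omega(\log_\kappa n)$.

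For (d), we use the theorem of Stiebitz on iterated generalized Mycielski graphs (see \cite{GJS04}). For all $\kappa\ge2$ and $T\ge1$, it provides a graph with at most $(T+2)^\kappa$ nodes, chromatic number $\kappa+1$, and no odd cycle of length at most $2T+1$. This graph is $T$-locally bipartite, and we can take $T=\lfloor n^{\delta/\kappa}\rfloor-2$.
\end{proof}

\subsection{The cluster tree}

Fix integers $h\ge3$ and $\beta\ge4(h+1)$. We define a rooted tree of \emph{types}. Each type $\tau$ has a time $t(\tau)$, and each type other than the root has an index $j(\tau)$. The root $o$ has time $0$. A type of time $h$ is a leaf. A type $\tau$ of time less than $h$ has a child $\tau i$ for each $i\in\{0,\dots,h\}$ other than its index, with
\[
t(\tau i)=\max\{t(\tau)+1,\,i\},\qquad j(\tau i)=i+1 .
\]
The tree has depth at most $h$, and $j(\tau)\le t(\tau)+1$.

The graph $H$ has a cluster $V_\tau$ for each type. At depth $d$, the cluster size is $M_0(2/\beta)^d$, where $M_0=\beta^{2h+1}\prod_{j=1}^{h+1}(\beta^j+1)$. Join $V_\tau$ to $V_{\tau i}$ by disjoint complete bipartite graphs, so that each node of $V_\tau$ has $2\beta^i$ neighbors in $V_{\tau i}$ and each node of $V_{\tau i}$ has $\beta^{i+1}$ neighbors in $V_\tau$. For $\tau\ne o$, also partition $V_\tau$ into cliques of size $\beta^{j(\tau)}+1$. The choice of $M_0$ gives the required divisibility. The number of non-root nodes is at most
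\[
M_0\sum_{d\ge1}\bigl(2(h+1)/\beta\bigr)^d\le\eta M_0,\qquad\text{where }\eta=4(h+1)/\beta .
\]
Let $H^+$ consist of two copies of $H$, with an edge between the two copies of each node.

Let $\col_0$ be constant, and let $\col_{d+1}(v)$ be the multiset of the values of $\col_d$ on the neighbors of $v$. In each of $H$ and $H^+$, the color $\col_d(v)$ depends only on the type of $v$.

\begin{lemma}\label{lem:colors}
In each of $H$ and $H^+$, and for $0\le d\le h$, all types of time at most $h-d$ have the same color $\col_d$.
\end{lemma}

\begin{proof}
The case $d=0$ is trivial. Assume the claim for all values up to $d<h$, and let $t(\tau)\le h-d-1$. Divide the neighbors in $H$ of a node of type $\tau$ into groups $0,\dots,h$. For $i\ne j(\tau)$, group $i$ consists of the neighbors of type $\tau i$. If $\tau\ne o$, group $j(\tau)$ consists of the neighbors of the parent type and of type $\tau$; note that $j(\tau)\le h-d$. In every case group $i$ has $2\beta^i$ members.

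If $i\le h-d$, all members of group $i$ have time at most $h-d$, and so have the common color $\col_d$. The same is true of the additional neighbor in $H^+$.

If $i>h-d$, then $\tau i$ has time $i$ and index $i+1$. These two numbers determine the subtree of types rooted at $\tau i$ and all its degrees. The only other type adjacent to this subtree is $\tau$. By induction, the colors $\col_0,\dots,\col_{d-1}$ of $\tau$ do not depend on the choice of $\tau$. An induction on $e\le d$ now shows that $\col_e$ on the subtree does not depend on $\tau$ either.

Thus each group contributes a multiset that is independent of $\tau$, and so $\col_{d+1}$ is independent of $\tau$.
\end{proof}

Set $T=h-1$ and $g=2T+2$. Apply Lemma~\ref{lem:lift} to $H$ or $H^+$ with the cliques above, and delete the nodes on cycles of length at most $g$. Call the result $G$ or $G^+$, respectively. It has $\beta^{O(h^3)}$ nodes and is $T$-locally a forest. Let $\nu$ be the number of \emph{roots}, that is, nodes of type $o$, in the lift. There are at most $\eta\nu$ other nodes. Call a node \emph{intact} if its distance in the lift from every deleted node exceeds $g$. At most $q/\beta\le\nu/\beta$ nodes of the lift are not intact.

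Call a node \emph{generic} if its type is $o$ or $o0$. These types have time at most $1$, so all generic nodes have the same color $\col_T$. By induction on $d$, the tree of non-backtracking walks of length at most $d$ from $u$ that do not start along the edge $uv$ is determined by $\col_d(u)$ and $\col_{d-1}(v)$. Likewise, the full tree is determined by $\col_d(u)$. Near intact nodes, radius-$T$ balls around nodes and edges are trees and are unaffected by the deletion. We conclude:
\begin{itemize}
\item[($*$)] All generic nodes that are intact or adjacent to an intact node have the same $T$-view. All edges with two generic endpoints, at least one of them intact, have the same $T$-view.
\end{itemize}

\subsection{MIS, matching and vertex cover}

\begin{proof}[Proof of Theorem~\ref{thm:apps}(a) and (b)]
In part (a), put $\alpha=2$. Let $\beta=\lceil C\alpha h^3\rceil$, where $C$ is an absolute constant so large that
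\[
\alpha\eta\le1/100\qquad\text{and}\qquad 40(h+1)^2\ln\beta\le\beta .
\]
Then $G$ and $G^+$ have $\alpha^{O(h^4)}$ nodes. We may assume that $\log_\alpha\Delta$ is large. Choose $h=\Theta((\log_\alpha\Delta)^{1/4})$ so that both graphs have at most $\Delta^\delta$ nodes. In particular, their degrees are at most $\Delta$. Since $\log T=\Omega(\log\log_\alpha\Delta)$, it suffices to rule out algorithms with at most $\gamma\log T$ rounds, for a small constant $\gamma$.

In (a), apply Theorem~\ref{thm:main} to $\cF=\{G\}$ and the family of forests of degree at most $\Delta$. Conditioning on success gives a $(T,5/n)$-non-signaling outcome that is always valid.

In (b), first spend $O(1)$ rounds to replace any infeasible output by a trivial feasible one. Then apply Lemma~\ref{lem:ns} to $W=kG$ for vertex cover, or $W=kG^+$ for matching, padded with isolated nodes.

\paragraph{Vertex cover.}
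An intact root has a neighbor of type $o0$, and one of the two is in the cover. By ($*$), the root is in the cover with probability at least $1/3$. So the expected size of the cover of $G$ is at least $\nu/4$. On the other hand, the non-root nodes cover $G$. The expected size of the output on $W$ is therefore at most $\alpha k\eta\nu+1<k\nu/4$, a contradiction.

\paragraph{Maximal matching.}
Let each node also output whether it is matched. The matched nodes form a vertex cover, so as above their expected number is at least $\nu/4$. But every edge of $G$ has a non-root endpoint, so at most $2\eta\nu<\nu/4$ nodes are matched.

\paragraph{Approximate matching.}
An intact node of type $o0$ in $G^+$ has $\beta$ edges to roots. One of them is chosen with probability at most $1/\beta$. By ($*$), every edge between two intact roots is chosen with probability at most $1/\beta+1/n\le2/\beta$. There are at most $\nu/2$ such edges, and every other edge has a non-root or non-intact endpoint. The expected size of the matching in $G^+$ is thus at most $\nu/\beta+\eta\nu+\nu/\beta\le2\eta\nu$.

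The edges between roots form a matching of size at least $\nu/2-\nu/\beta\ge\nu/3$. So the expected size of the output on $W$ is at least $k\nu/(6\alpha)>2k\eta\nu$, a contradiction.

\paragraph{MIS.}
The lift has $2\nu/\beta$ nodes of type $oi$. By Lemma~\ref{lem:lift}(ii), an independent set contains at most a fraction
\[
f_i=\frac{2\ln(\beta^{i+1}+1)+5}{\beta^{i+1}+1}\le\frac{5(i+1)\ln\beta}{\beta^{i+1}}
\]
of them. Each has at most $\beta^{i+1}$ root neighbors. Summing over $i$, at most $10(h+1)^2(\ln\beta)\nu/\beta\le\nu/4$ roots have a neighbor in the set. So every MIS of $G$ contains at least $\nu/2$ intact roots, and some intact root is chosen with probability at least $1/2$.

At least half of the nodes of type $o0$ are intact. So one of these is chosen with probability at most $2f_0\le1/4$. By ($*$), the two probabilities differ by at most $5/n$, a contradiction.
\end{proof}

\paragraph{Uniform algorithms.}
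For uniform algorithms, Theorem~\ref{thm:apps} needs only the uniform conjecture. The hard graph fits on one machine and can be found by exhaustive search. The proof uses polynomially many switches and tests, since each test either checks validity or reads one output bit. The reduction can therefore estimate all the acceptance probabilities in parallel by sampling, and pick a switch, a test and a threshold itself.

\section{Separation between Stable and Unstable \MPC{} for an \LCL{} Problem}

We now prove Theorem~\ref{thm:lcl}. The problem is to predict each bit of a sequence from the preceding bits, at a node far from where the true bit is stored. Mistakes add to a debt and correct predictions reduce it. The debt must be written in unary in a row of bounded length. No local predictor can do well on a random sequence. An \MPC{} algorithm, however, can first collect statistics of the whole input, which contains only $n$ substrings of each length.

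\subsection{The problem}

\paragraph{Input.}
The input is any graph of maximum degree at most $5$. Each node $y$ has a bit $b(y)$, and each edge has a direction and a color from $\{a,s,p\}$. An $a$-edge from $y$ to $z$ defines $a(y)=z$ if it is the only $a$-edge leaving $y$ and the only one entering $z$. Define $s$ and $p$ in the same way. Then $a,s,p$ are partial injections.

A \emph{head} is a node outside the image of $a$. The \emph{row} of a head $v$ is $v,a(v),a^2(v),\dots$. Rows are finite and disjoint. A node $y$ is
\begin{itemize}
\item \emph{$p$-good} if $p(y)$ and $a(p(y))$ are defined, $b(p(y))=b(y)$, and $p(a(y))=a(p(y))$ whenever $a(y)$ is defined;
\item \emph{$s$-good} if $s(y)$ is defined, and either $a(y)$ and $a(s(y))$ are both undefined, or both are defined with $s(a(y))=a(s(y))$ and $b(a(y))=b(s(y))$.
\end{itemize}
Thus a $p$-good row is a strictly shorter copy of the row it points to. An $s$-good row is a shift of the row it points to, with one new bit in front.

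\paragraph{Output.}
Each node outputs a guess $g(y)\in\{0,1\}$, alarm bits $f_p(y)$ and $f_s(y)$, and a symbol $d(y)\in\{+,-,\bot\}$. The node \emph{has a token} if $d(y)\ne\bot$.

A pair of heads $(v,u)$ is a \emph{page link} if $u=p(v)$ and $f_p(v)=0$. It is a \emph{base link} if $u=s(v)$, $f_s(v)=0$ and $p(u)$ is undefined. A base link is \emph{wrong}, with score $+1$, if $g(u)\ne b(v)$. Otherwise it is \emph{right}, with score $-1$. The constraints are as follows, where a statement about an undefined node is false.
\begin{enumerate}
\item[(C1)] For $e\in\{p,s\}$: if $f_e(y)=1$ and $y$ is $e$-good, then $f_e(a(y))=1$.
\item[(C2)] For a page link $(v,u)$, we have $g(v)=g(u)$.
\item[(C3)] If a base link $(v,u)$ is wrong, then $d(v)=+$. If it is right and $a(u)$ has a token, then $d(v)=-$.
\item[(C4)] If $d(y)=+$ and $s(y)$ has a token, then $d(a(y))=+$. If $d(y)=-$ and $a^2(s(y))$ has a token, then $d(a(y))=-$.
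\end{enumerate}
These constraints have constant radius, so they define an \LCL{} problem $\Pi$. Constraint (C1) is the usual device of pointing to a defect in the input; see, for example, \cite{BBOS20}.

\subsection{Locality lower bound}

\begin{proof}[Proof of Theorem~\ref{thm:lcl}(a)]
Let $\ell$ be large and $m=\ell^2$. For bits $x=(x_{1-\ell},\dots,x_m)$, define a graph $G(x)$ on the nodes $(i,t,j)$ with $0\le i\le m$, $0\le t<\ell$ and $0\le j<\ell-t$. Set
\[
b(i,t,j)=x_{i-j},\quad a(i,t,j)=(i,t,j+1),\quad p(i,t,j)=(i,t-1,j),\quad s(i,0,j)=(i-1,0,j),
\]
whenever the target exists. The graph has at most $\ell^4$ nodes and maximum degree $5$. Fix IDs that do not depend on $x$. Let $g_i$ be the guess at the \emph{tip} $(i,\ell-1,0)$. For $1\le i\le m$, let $\xi_i=+1$ if $g_{i-1}\ne x_i$, and $\xi_i=-1$ otherwise.

Consider a valid output. All nodes with $t\ge1$ are $p$-good, and all nodes with $t=0$ and $i\ge1$ are $s$-good. Applying (C1) backwards along each row shows that the corresponding alarms are off. By (C2), $g(i,0,0)=g_i$. So the heads $(i,0,0)$ and $(i-1,0,0)$ form a base link of score $\xi_i$.

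Let $D_i\in[0,\ell]$ be the length of the initial run of tokens in the row of $(i,0,0)$. If $\xi_i=+1$, then (C3) and (C4) force $+$ on the first $D_{i-1}+1$ nodes of this row. If $\xi_i=-1$, they force $-$ on the first $\max\{0,D_{i-1}-1\}$ nodes. Hence $D_i\ge D_{i-1}+\xi_i$, and every valid output satisfies $\sum_i\xi_i\le\ell$.

Now take an $(\ell-2,0)$-non-signaling outcome, and let $x$ be uniformly random. The $(\ell-2)$-view of the tips $0,\dots,i-1$ contains no node with $t=0$. It therefore depends only on the bits before $x_i$. It follows that $x_i$ is independent of these bits and $g_0,\dots,g_{i-1}$ taken together. So $\xi_1,\dots,\xi_m$ are independent uniform signs. By the central limit theorem, their sum exceeds $\ell=\sqrt m$ with probability at least $1/10$. The outcome thus fails with probability at least $1/10$ on some $G(x)$.
\end{proof}

\subsection{A fast unstable algorithm}

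\begin{proof}[Proof of Theorem~\ref{thm:lcl}(b)]
Let $B=\lceil20\ln n\rceil$. Let $w(y)$ be the string $b(y)\,b(a(y))\cdots$, cut off after $B$ bits. A head is \emph{long} if its row has more than $B$ nodes, and \emph{short} otherwise.

\paragraph{Alarms.}
Set $f_e(y)=1$ if and only if one of $y,a(y),\dots,a^B(y)$ exists and is not $e$-good. This satisfies (C1). Induction along the row gives two facts.
\begin{enumerate}
\item[(P)] Let $(v,u)$ be a page link. If $v$ is long, then $u$ is long and $w(u)=w(v)$. If $v$ is short, then the row of $u$ is strictly longer than that of $v$.
\item[(S)] Let $(v,u)$ be a base link. For $j\le B$, the node $a^j(v)$ exists if and only if $a^j(u)$ does, and then $s(a^j(v))=a^j(u)$. So both heads are short or both are long. If they are long, $w(v)$ consists of the first $B$ bits of $b(v)\,w(u)$.
\end{enumerate}

\paragraph{Guesses.}
We use a weighted form of the halving algorithm from online learning (see \cite{Lit88}). For a string $z$ of at most $B$ bits, let $\#(z)$ be the number of nodes $y$ in the \emph{entire input} such that $z$ is a prefix of $w(y)$. This is the only unstable step. The empty string has count $n$. Since $a$ is injective, $\#(0z)+\#(1z)\le\#(z)$ for $|z|<B$. With $\lambda=1.1$, define for strings $w$ of at least $B$ bits
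\[
\Phi(w)=\sum_{j=0}^{B}\lambda^j\,\#(w_1\cdots w_j).
\]
The guesses are chosen as follows.
\begin{itemize}
\item A long head $u$ guesses the bit $x$ that maximizes $\Phi(x\,w(u))$, with ties going to $0$.
\item A short head $v$ with a page link $(v,u)$ copies the guess of $u$. By (P), this recursion ends within $B$ steps.
\item A short head $u$ with $p(u)$ undefined guesses $b(s^{-1}(u))$, if this is defined.
\end{itemize}
All other guesses are $0$. By (P), constraint (C2) holds. All base links between short heads are right.

We claim that any $B$ consecutive base links between long heads have negative total score. The links need not be distinct. For a long head $u$, write $\Phi_u=\Phi(w(u))$. Since $\#(w(u))\ge1$, we have
\begin{equation}\label{eq:phi}
10n\le\lambda^B\le\Phi_u\le(B+1)\,n\,\lambda^B .
\end{equation}
The inequality for $\#$ gives
\[
\bigl(\Phi(0\,w(u))-n\bigr)+\bigl(\Phi(1\,w(u))-n\bigr)\le\lambda\Phi_u ,
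\]
and both terms on the left are nonnegative. By (S), a base link $(v,u)$ therefore has $\Phi_v\le n+\lambda\Phi_u\le1.2\,\Phi_u$. If the link is wrong, then $b(v)$ gives the smaller of the two terms, so $\Phi_v\le n+\lambda\Phi_u/2\le0.65\,\Phi_u$. If at least half of $B$ consecutive links were wrong, $\Phi$ would be multiplied by at most $0.78^{B/2}<n^{-2}$. This contradicts \eqref{eq:phi} and proves the claim.

\paragraph{Tokens.}
From a head $v$, follow base links for as long as possible, but for at most $B$ steps. Let $D(v)\in[0,B]$ be the largest total score of an initial segment of this walk, including the empty segment. Short heads have $D(v)=0$. By the claim, any $B+1$ consecutive links have total score at most $0$. Hence every base link $(v,u)$ satisfies
\[
D(v)=\max\{0,\;D(u)+\text{score}(v,u)\}.
\]
Put a token on the first $D(v)$ nodes of the row of $v$, using $+$ if its base link is wrong and $-$ if it is right. All other nodes output $\bot$.

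For a wrong link, $D(v)=D(u)+1\ge1$, which gives (C3). If $a^j(v)$ and $s(a^j(v))=a^j(u)$ both have tokens, then $j+1<D(v)$, which gives (C4). For a right link, $D(v)\ge D(u)-1$. A token at $a(u)$ then implies $D(v)\ge1$, and a token at $a^{j+2}(u)$ implies $j+1<D(v)$. So (C3) and (C4) hold in this case too.

\paragraph{Complexity.}
The algorithm has a constant number of stages. In each, nodes follow one of the partial injections or its inverse for $O(B)$ steps, or count and look up $O(nB)$ strings of at most $B$ bits. The first kind of stage takes $O(\log B)$ rounds by pointer doubling. The second takes $O(1)$ rounds by sorting. The total is $O(\log\log n)$ rounds and $\widetilde O(n)$ space.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lcl}(c)]
Combine part (a) with Corollary~\ref{cor:blackbox} for $N=\lfloor(\log_2n)^{1/3}\rfloor$, and with Theorem~\ref{thm:stable} for $R=0$, $\Delta=5$ and $N=\lfloor n^{\delta/2}\rfloor$.
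\end{proof}

\subsection{A larger gap for replicable problems}

In the problem \textsc{Agree}, each node has an input bit and must output a bit. Adjacent nodes must have equal outputs, and at least half of all nodes must output their own input.

\begin{proposition}\label{prop:maj}
\textsc{Agree} is $1$-replicable and has a deterministic $O(1)$-round algorithm. Under the connectivity conjecture, every randomized component-stable algorithm for it needs $\Omega(\log n)$ rounds, even on disjoint unions of paths.
\end{proposition}

\begin{proof}
For the algorithm, let all nodes output the majority bit of the whole input.

For replicability, suppose that a labeling agrees with the input on fewer than half of the nodes of $G$. Then $|V(G)|$ or more copies of it have at least $|V(G)|$ more disagreements than agreements. Fewer than $|V(G)|$ isolated nodes cannot make up the difference. The constraint on adjacent nodes is local.

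On an $N$-node path with constant input, the output must equal the input. Consider a \LOCAL{} algorithm with at most $N/3$ rounds and success probability $1-1/N$. On the path whose first half has input $0$ and whose second half has input $1$, it outputs different bits at the two ends with probability at least $1-2/N$. So no such algorithm exists for large $N$, and Theorem~\ref{thm:stable} applies.
\end{proof}

\section{Conclusions}

Under the connectivity conjecture, the $\Omega(\log\log n)$ lower bounds for MIS, matching, vertex cover and coloring forests hold for all low-space \MPC{} algorithms. For stable algorithms, \LOCAL{} lower bounds lift over their whole range. For arbitrary algorithms they do not, even for \LCL{} problems, because an algorithm can exploit the fact that its input contains only polynomially many local patterns.

Our results do not remove stability from every earlier bound. The $\Omega(\log\log\log n)$ bound for sinkless orientation \cite{GKU19} remains open for unstable algorithms. So does an $\Omega(\log\log^*n)$ bound for $3$-coloring cycles. There our method cannot help, since finitely dependent colorings exist \cite{HL16}. For MIS on general graphs, a large gap remains between $\Omega(\log\log n)$ and the $\widetilde O(\sqrt{\log n})$ upper bound of \cite{GU19}.

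\end{document}
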